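\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Griff}{\operatorname{Griff}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}
\title[Vanishing theorems for Griffiths groups]{Noether--Lefschetz loci and algebraic equivalence: Vanishing theorems for Griffiths groups of $K$-trivial threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an involution of a Calabi--Yau threefold which preserves the holomorphic three-form and has a fixed point acts as the identity on the Griffiths group, and that a quotient of a Calabi--Yau threefold with geometric genus zero has no Griffiths group. We also prove that, in any non-isotrivial family of Calabi--Yau threefolds, a homologically trivial one-cycle on a fiber has a multiple which can be deformed to zero through cycles in the fibers. No hypothesis is made on how the threefolds are presented or on the deformation theory of the curves.
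\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the question of when homologous curves on a Calabi--Yau threefold are algebraically equivalent. By a Calabi--Yau threefold we mean a smooth connected complex projective threefold $X$ with $K_X$ trivial and $H^1(\cO_X)=0$. Its Griffiths group $\Griff(X)$ consists of the homologically trivial one-cycles modulo algebraic equivalence. Griffiths \cite{G} showed that this group is non-zero for a very general quintic, Clemens \cite{C1} that it has infinite rank, and Voisin \cite{V2} that the same holds for a very general deformation of any non-rigid Calabi--Yau threefold.

The generalized Bloch conjecture, together with \cite{BS}, predicts that the holomorphic three-form is responsible for all of this. A part of the motive of $X$ that does not carry the three-form should have an intermediate Jacobian parametrized by algebraic cycles, as the generalized Hodge conjecture asserts, and it should have no Griffiths group. We prove the vanishing of the Griffiths group when the three-form is removed by passing to a quotient or to the anti-invariant part of an involution with fixed points. We also prove a variational statement valid for all non-isotrivial families.

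Clemens \cite{C2} approached the Hodge-theoretic half of the prediction by bounding from below the dimension of a relative Hilbert scheme, for curves which are unobstructed in an ambient variety. We start from a count of the same kind, made for divisor classes on surfaces in $X$, where nothing need be assumed about the curves. The closest earlier result is Voisin's theorem \cite{V1} on zero-cycles of quintics with an involution; the idea of studying anti-invariant classes on invariant surfaces is hers. Bardelli \cite{Ba} proved the generalized Hodge conjecture for a family of intersections of four quadrics with an involution, and \cite{V3} passes from that conjecture to zero-cycles for complete intersections in varieties with trivial Chow groups. As far as we know, the earlier cases of our vanishing theorems all go through zero-cycles and use a special description of $X$. Our argument works with one-cycles directly.

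\subsection{The result}

\begin{theorem}\label{A}
Let $\sigma$ be an involution of a Calabi--Yau threefold $X$ which preserves the three-form and has a fixed point. Then $\sigma$ acts as the identity on $\Griff(X)$. The same holds for any automorphism of order a power of $2$ which preserves the three-form and fixes a curve pointwise.
\end{theorem}

\begin{theorem}\label{B}
Let a finite group $G$ act on a Calabi--Yau threefold $X$ without preserving the three-form. Then $\Griff(X')=0$ for every smooth projective threefold $X'$ birational to $X/G$.
\end{theorem}

\begin{theorem}\label{C}
Let $X/T$ be a smooth projective family of Calabi--Yau threefolds over a smooth connected curve, with Kodaira--Spencer map not identically zero. Let $Z$ be a homologically trivial one-cycle on any fiber. Then a positive multiple of $Z$ is a sum of differences $[C]-[C']$, where $C$ and $C'$ lie in the same connected component of the relative Hilbert scheme of curves of $X/T$.
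\end{theorem}

In Theorem \ref{C} the curve $T$ need not be complete, so no singular threefolds intervene.

\subsection{The setting: Invariant surfaces on $K$-trivial threefolds}\label{set}

Let $T$ be a point or a smooth connected curve, and let $X/T$ be a smooth projective family of Calabi--Yau threefolds. If $T$ is a curve, we assume that the Kodaira--Spencer map is not identically zero. Let a finite group $G$ act on $X$ over $T$, freely outside a subset of dimension $\leq 1$ in each fiber. Fix a character $\chi:G\rightarrow\{\pm1\}$; a superscript $\chi$ denotes the corresponding eigenspace. Let $H$ be the pull-back of a relatively very ample line bundle on $X/G$, and put
\begin{equation*}
V_n=H^0(X_t,nH)^G,\qquad W_n=H^0(X_t,K+nH)^{\chi}.
\end{equation*}
Let $U_n\rightarrow T$ be the bundle of projective spaces $\mathbb{P}(V_n)$, and $U_n^{\circ}$ the open set of smooth surfaces. For such a surface $S=\{f=0\}$, the map $a\mapsto\operatorname{res}(a/f)$ identifies $W_n/fW_0$ with $H^0(K_S)^{\chi}$. Call the dimension of this space $p_n$. On $U_n^{\circ}$ we have the variation of Hodge structure
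\begin{equation*}
\HH_n=\ker\left(H_2(S;\Q)\rightarrow H_2(X_t;\Q)\right)^{\chi}
\end{equation*}
of weight zero. We say that a complex class $\lambda$ is \emph{Hodge} at $u\in U_n^{\circ}$ if it lies in $F^0$, that is, if its $p_n$ periods vanish. The locus where a flat class is Hodge therefore has dimension at least
\begin{equation*}
v_n=\dim U_n-p_n
\end{equation*}
at each of its points. Our standing assumption is that
\begin{equation}\label{hyp}
v_n\geq1\quad\text{for all }n\gg0.
\end{equation}

Let $\mathcal{A}$ be the $\Q$-vector space of one-cycles in the fibers of $X/T$, modulo the differences $[C]-[C']$ of Theorem \ref{C}. If $T$ is a point, this is the space of one-cycles modulo algebraic equivalence. The main theorem, Theorem \ref{main}, says that (\ref{hyp}) forces the $\chi$-part of every homologically trivial cycle to vanish in $\mathcal{A}$.

\subsection{The tool: Transcendence of periods}

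Let $\VV$ be an admissible graded-polarizable variation of mixed Hodge structure, with an integral lattice, on a smooth irreducible variety $B$. All our variations are subquotients of geometric ones. For an irreducible subvariety $Y\subseteq B$, let $\M_Y$ be the identity component of the Zariski closure of the monodromy on the smooth locus of $Y$. If $Y$ contains a Hodge-generic point of $B$, then $\M_Y$ is normal in $\M_B$ \cite{An}. If $\VV$ is pure, then $\M_Y$ is semisimple, and it is trivial only when the period map is constant on $Y$ \cite{De}.

We use the Ax--Schanuel theorem in the form given by Bakker and Tsimerman \cite[Theorem 1.3]{BT}; see also \cite{BCFN}. The Zariski closure of the graph of a flat frame of $\VV|_Y$, in the algebraic frame bundle, is a torsor over the smooth locus of $Y$ under a group with identity component $\M_Y$. The theorem says that, if $\Lambda$ is an irreducible analytic germ which is Zariski dense in $Y$, then the part of the graph over $\Lambda$ has Zariski closure of dimension at least $\dim\Lambda+\dim\M_Y$. Evaluating the frame on one vector, we have:

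\begin{corollary}\label{AS}
Let $A_y\subseteq\VV_{y,\C}$ be an algebraic family of subvarieties, and let $\lambda$ be a flat section with $\lambda\in A_y$ for all $y\in\Lambda$. Suppose that, for general $y\in Y$ and every determination of $\lambda$ at $y$, the set $A_y\cap\M_Y\lambda$ has codimension at least $c$ in $\M_Y\lambda$. Then $\dim\Lambda\leq\dim Y-c$.
\end{corollary}

The use of Ax--Schanuel theorems to show that Hodge loci through generic points have the expected dimension is due to Eterovi\'c--Scanlon \cite{ES} and Khelifa--Urbanik \cite{KU}.

\subsection{Organization of the proof}

A rational Hodge class $\lambda$ on a surface determines an element $c(\lambda)\in\mathcal{A}$. By (\ref{hyp}) the surface moves with $\lambda$, and it may acquire nodes. At that moment we can add to $\lambda$ a multiple of the vanishing cycle without changing $c(\lambda)$, since the exceptional curves are contracted in $X$. If the vanishing cycles met in this way span $\lambda$, we get $c((1+s)\lambda)=c(\lambda)$ for small rational $s$, and so $c(\lambda)=0$. After preliminaries in \S\ref{prelim}, this argument is made in \S\ref{van}.

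It applies only to loci of the expected dimension, whereas a given curve lies only on very special surfaces $S_1$. In \S\ref{red} we add to $S_1$ a surface $S_2$ of much larger degree and smooth the union, using the degeneration of \cite{GH}. We find classes whose loci have the expected dimension and reach both the reducible surfaces and the nodal ones. Comparing the two limits proves the main theorem in \S\ref{mainsec}.

\section{Surfaces and their periods}\label{prelim}

\subsection{The cycle of a Hodge class}

If $\lambda\in\HH_n$ is rational and Hodge at $u$, it is the class of a $\Q$-divisor on $S_u$. This divisor is unique up to algebraic equivalence, so it defines $c(u,\lambda)\in\mathcal{A}$.

\begin{lemma}\label{rep}
Let $Z$ be a homologically trivial one-cycle on $X_t$. For every $m\gg0$, the class of $\sum_{h\in G}\chi(h)hZ$ is $c(u,\lambda)$ for some $u\in U_m^{\circ}$ and some $\lambda$.
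\end{lemma}

\begin{proof}
By Riemann--Roch, $CH^2(X_t)_{\Q}$ is spanned by second Chern classes of vector bundles, which we may take as positive as we like. These classes are represented by degeneracy loci of general sections. By a dimension count, these loci are smooth curves in the free locus of $G$, and all their translates are disjoint. For $m\gg0$, a general member of $|mH|$ on $X_t/G$ containing their images is smooth along them. Its preimage is smooth by Bertini's theorem.
\end{proof}

\begin{lemma}\label{limit}
Let $\Delta\rightarrow U_n$ be a holomorphic disk, with $S_s$ smooth for $s\neq0$ and $S_0$ reduced. Let $\lambda$ be a single-valued flat rational class on $\Delta-\{0\}$ which is everywhere Hodge. Then $c(s,\lambda)$ is independent of $s$. It is the class of a Weil $\Q$-divisor $Z_0$ on $S_0$ such that
\begin{equation*}
Z_0\cdot\alpha=\lambda\cdot\alpha_s
\end{equation*}
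for every topological $2$-cycle $\alpha$ in the smooth locus of $S_0$, where $\alpha_s$ is the transport of $\alpha$ to a nearby fiber.
\end{lemma}

\begin{proof}
For each $s\neq0$ we can write $j\lambda=[C^+]-[C^-]$, with $j$ a positive integer and $C^{\pm}$ effective. The relative Hilbert scheme of pairs of curves on the $S_s$ has countably many irreducible components, each proper over $\Delta$. So one component contains such pairs for uncountably many $s$, and it surjects onto $\Delta$. Its part over $\Delta-\{0\}$ is connected, so the identity holds all along that part. Take a disk in the component centered over $0$, and let $Z_0$ be the limit of $(C^+-C^-)/j$. The family of surfaces is smooth near $\alpha$, so the intersection number is constant.
\end{proof}

In particular $c$ is constant on every connected locus in $U_n^{\circ}$ along which $\lambda$ stays Hodge.

\subsection{Nodal surfaces}

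Let $D_n\subseteq U_n$ be the set of surfaces whose singular locus is one free orbit of nodes. For $n\gg0$ it is a smooth irreducible locally closed hypersurface. Near a point of $D_n$ we always replace $U_n$ by its double cover branched along $D_n$. There the family has a simultaneous resolution \cite{At}, so $\HH_n$ and its periods extend across $D_n$. If $\delta_0$ is the class of one exceptional curve, put
\begin{equation*}
\delta=\sum\nolimits_{h\in G}\chi(h)h\delta_0\in\HH_n.
\end{equation*}
Then $\delta^2\neq0$ and $\delta$ is Hodge along $D_n$. So $\delta^{\bot}$ is a variation on $D_n$, again with $p_n$ periods.

\subsection{Local Torelli and monodromy}

Let $R$ denote a smooth intersection of members of $U_m$ and $U_n$ lying in the free locus of $G$, and put $\TT=H_1(R;\Q)^{\chi}$. The next lemma is an equivariant form of results of Green \cite{Gr}.

\begin{lemma}\label{torelli}
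For $m,n\gg0$, the period maps of $\HH_n$ on $U_n^{\circ}$, of $\delta^{\bot}$ on $D_n$, and of $\TT$ on the space of pairs $(t,R)$ are immersions for fixed $t$. They are immersions in all variables wherever the Kodaira--Spencer map of $X/T$ is injective.
\end{lemma}

\begin{proof}
Write $X$ for the fiber. All sheaves below vary in bounded families, so the bounds on $m,n$ are uniform. We have $H^0(T_X)=0$, and $H^1(T_X\otimes I)=0$ when $I$ is the ideal of $S$ or of $R$. Hence $T_X$ has no sections on $S$ or $R$, and $H^1(T_X)$ restricts injectively. So a non-zero tangent vector of the kind considered has non-zero class $\xi$ in $H^1(T_S)$ or $H^1(T_R)^G$. We must show that $\xi$ does not annihilate all forms of character $\chi$.

For $R$ it suffices that products of two elements of $H^0(K_R)^{\chi}$ span $H^0(2K_R)^G$. Let $\mathcal{K}$ be the $\chi$-part of the direct image of $K_X$ on $X/G$. For $l=m+n$ large,
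\begin{equation*}
H^0(\mathcal{K}(l))^{\otimes2}\rightarrow H^0(\mathcal{K}^{\otimes2}(2l))
\end{equation*}
is onto. The target surjects onto $H^0(2K_R)^G$ by the Koszul complex and Serre vanishing.

For $S$, put $L=nH$, so that $K_S=L|_S$, and let $\mathfrak{n}$ be the ideal of the nodes, if there are any. The sequence
\begin{equation*}
0\rightarrow T_S\rightarrow T_X|_S\overset{df}{\longrightarrow}\mathfrak{n}(L)\rightarrow0
\end{equation*}
gives connecting maps $\rho_j:H^0(S,\mathfrak{n}((j+1)L))\rightarrow H^1(T_S(jL))$. The map $\rho_2$ is onto by Serre vanishing, and its target is dual to $H^1(T_S)$ because $T_S$ is reflexive. If $\xi$ annihilates $W_n$, it is orthogonal to $\rho_2(aa')=a\rho_1(a')$ for all $a\in W_n$. So it suffices that $H^0(S,\mathfrak{n}(3L))$ be spanned by the products $aa'$ and the image of $df$.

Let $\mathfrak{b}\subseteq\cO_X$ be the ideal generated by the local sections of $\mathcal{K}$. It defines a scheme $F$ of dimension $\leq1$ which misses the nodes. For $n\gg0$ the products $aa'$ span $H^0(X,\mathfrak{b}\mathfrak{n}(3L))$, by the same multiplication argument on $X/G$. The quotient of $H^0(S,\mathfrak{n}(3L))$ by their span is $H^0(F\cap S,3L)$. Finally $H^0(X,T_X(2L))$ surjects onto $H^0(F\cap S,T_X(2L))$, because $H^1(F,T_X(L))=0$, and $df$ is surjective along the finite scheme $F\cap S$. (It is finite since an invariant equation vanishing on a curve with non-trivial stabilizer is singular along that curve.)
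\end{proof}

\begin{lemma}\label{mono}
For fixed $t$ and $n\gg0$, the connected monodromy groups of $\HH_n$ and of $\delta^{\bot}$ are the special orthogonal groups. For $m\gg0$, fixed $S_1\in U_m^{\circ}$ and $n\gg m$, that of $\TT$, as $R$ varies in $S_1$, is the symplectic group.
\end{lemma}

\begin{proof}
In each case we have the $\chi$-part $V$ of the vanishing homology of invariant divisors on a smooth variety $P$. Here $P$ is $X_t$, or the blow-up of $X_t$ along a free orbit, or $S_1$. On the blow-up we use $|nH-2E|$, with $E$ the exceptional divisor.

First, $V_{\C}$ is irreducible. Indeed the $\chi$-part of the direct image of $\C_P[\dim P]$ on $P/G$ is a simple perverse sheaf. The Radon transform is an equivalence on perverse sheaves modulo constant ones (\cite{Br}, \cite[Chapter IV]{KW}), so $V_{\C}$ has at most one non-constant constituent. And $V$ is semisimple without invariants, by the theorem of the fixed part.

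Second, the monodromy is generated by elements $\tau$ for which the rank of $\tau-1$ is bounded independently of $n$. Indeed it is generated by loops around general points of components of the discriminant. Such a point is a general divisor among those singular at some $x\in P$. By Bertini's theorem this divisor is smooth off $Gx$. Its Milnor number does not increase with $n$, and is bounded in $x$ by constructibility.

Third, for any even $j$ and all large $n$, we can impose an $A_j$-singularity along a free orbit and deform it versally. This gives $j$ independent vanishing cycles in $V$, each meeting the next, whose reflections or transvections belong to the monodromy.

The connected group $\M$ is semisimple, and non-trivial by Lemma \ref{torelli}. Its isotypic components in $V_{\C}$ are permuted transitively, so they have a common dimension, which is at least $2$. A reflection or transvection therefore preserves each of them. It follows that the $j$ vanishing cycles lie in a single component. For $j$ large, the generators $\tau$ cannot move a component, so there is only one. Thus $V_{\C}=V'\otimes V''$, where $\M$ acts irreducibly on $V'$ and the monodromy acts by tensor products. A reflection or transvection is not a tensor product on factors of dimension $\geq2$, so $\dim V''=1$. Finally, an irreducible semisimple Lie algebra normalized by a reflection or transvection is $\mathfrak{sl}$, $\mathfrak{so}$ or $\mathfrak{sp}$ \cite[Theorem 1.4]{Ka}.
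\end{proof}

\begin{corollary}\label{dim}
Let $B$ be $U_n^{\circ}$, a fiber of $U_n^{\circ}/T$, or $D_n$, with the variation $\HH_n$ or $\delta^{\bot}$. Let $\Lambda$ be an irreducible germ of positive dimension at a very general point of $B$, and $Y$ its Zariski closure. If a non-zero complex class is Hodge along $\Lambda$, then
\begin{equation*}
\dim\Lambda\leq\dim Y-p_n.
\end{equation*}
If two independent classes are Hodge along $\Lambda$, the inequality is strict.
\end{corollary}

\begin{proof}
The group $\M_Y$ is normal and non-trivial, so it is the special orthogonal group. The orbit of one class is dense in a quadric which does not contain $F^0$, so it meets $F^0$ in codimension $p_n$. The stabilizer of this class moves the second through an irreducible set of codimension $2$, which cannot lie in $F^0$. Apply Corollary \ref{AS}.
\end{proof}

The proof uses only that $\M_Y$ is the special orthogonal group.

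Let $\Sigma$ be the set of points at which some two-dimensional space of classes is Hodge along a germ of dimension $\geq v_n$. By semicontinuity of fiber dimension and properness of the Grassmannian, $\Sigma$ is a closed analytic set, in $U_n^{\circ}$ and also in the local double covers. It is nowhere dense by Corollary \ref{dim} and (\ref{hyp}). We call $z\in D_n$ \emph{good} if, near $z$, the set $\Sigma$ is contained in $D_n$. Good points are open and dense in $D_n$.

\section{Adding vanishing cycles}\label{van}

\begin{proposition}\label{key}
Let $\lambda$ be a rational class which is Hodge at a good point $z\in D_n$. Suppose that $\lambda\cdot\delta\neq0$, and that the $p_n$ periods of $\lambda$ have independent differentials on $T_zD_n$. Then $c(u,\lambda)=0$ for all $u\notin D_n$ near $z$ at which $\lambda$ is Hodge.
\end{proposition}

\begin{proof}
By the implicit function theorem, there is a neighborhood of $z$ in which the locus $\Lambda(\lambda')$ of each class $\lambda'$ near $\lambda$ is a connected manifold of dimension $v_n$ that meets $D_n$, and does so transversely. For rational $\lambda'$, write $c(\lambda')$ for the constant value of $c$ on $\Lambda(\lambda')-D_n$. In what follows $\lambda'$ is rational and sufficiently near $\lambda$, and $s$ is rational and sufficiently small.

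The loci of $\lambda'$ and $\lambda'+s\delta$ meet $D_n$ in the same points. Apply Lemma \ref{limit} to a disk in each locus through one such point. The two limit divisors have the same intersection numbers with all cycles in the smooth locus of the nodal surface. So their proper transforms on the resolution differ, in homology, by exceptional curves. These push forward to zero, and we get
\begin{equation}\label{move}
c(\lambda'+s\delta)=c(\lambda').
\end{equation}

After clearing denominators, $\Lambda(\lambda)-D_n$ is an open subset of a component of the relative Picard scheme over $U_n^{\circ}$. Let $N$ be the Zariski-open part of this component on which the periods have independent differentials. It is a smooth connected algebraic variety, and its monodromy group $\Pi$ on $\HH_n$ fixes $\lambda$. By the implicit function theorem again, a loop in $N$ with monodromy $\pi$ deforms to a path along which $\lambda'$ stays Hodge. This path runs from $\Lambda(\lambda')$ to $\Lambda(\pi\lambda')$, so $c(\pi\lambda')=c(\lambda')$. Combining this with (\ref{move}), we have, for each fixed $\pi\in\Pi$,
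\begin{equation}\label{move2}
c(\lambda'+s\pi\delta)=c(\pi^{-1}\lambda'+s\delta)=c(\pi^{-1}\lambda')=c(\lambda').
\end{equation}

The invariants of $\Pi$ form a sub-Hodge structure which is constant along $N$. If it were larger than $\Q\lambda$, its $F^0$ would have dimension at least $2$, and $\Lambda(\lambda)$ would lie in $\Sigma$. This is impossible because $z$ is good. So the invariants are $\Q\lambda$.

On the span of $\Pi\delta$, intersection with $\lambda$ is a non-zero invariant linear form. Since $\Pi$ acts semisimply \cite{De}, this span contains a non-zero invariant vector. Thus
\begin{equation*}
\lambda=\sum\nolimits_i a_i\pi_i\delta,\qquad a_i\in\Q,\ \pi_i\in\Pi.
\end{equation*}
Applying (\ref{move2}) once for each term gives $c(\lambda+s\lambda)=c(\lambda)$. The left side is $(1+s)c(\lambda)$, so $c(\lambda)=0$.
\end{proof}

\section{Reducible surfaces}\label{red}

Fix $m\gg0$ and a rational class $\lambda_1$ which is Hodge at a point of $U_m^{\circ}$. Take $n\gg m$, and put $k=p_m$ and $v=v_{m+n}$. We study the surfaces
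\begin{equation*}
F=f_1f_2+\varepsilon g=0,\qquad f_1\in V_m,\ f_2\in V_n,\ g\in V_{m+n}.
\end{equation*}
Write $S_i=\{f_i=0\}$ and $R=S_1\cap S_2$. Working Zariski-locally, we choose the equations $f_i$, and all bases below, algebraically in the parameters. Since $n\gg m$, the spaces $V_{m+n}$ and $W_{m+n}$ separate jets at free orbits, to any order and at any number of orbits that is bounded in terms of $m$.

\subsection{The normal cone}

The locus of $\lambda_1$ may be non-reduced and of excess dimension. To allow for this we use its normal cone. Let $s(u)\in\C^k$ be the vector of periods of $\lambda_1$. By the exponential sequence, the zero-scheme of $s$ is a germ of the relative Picard scheme, which is unramified over $U_m^{\circ}$. Modulo the square of its ideal, $s$ is the obstruction to extending the line bundle. So the normal cone, and the embedding of its fibers in $\C^k$ defined by $s$, are algebraic.

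This cone has pure dimension $\dim U_m$, and it is the fiber over $\varepsilon=0$ of the closure of
\begin{equation*}
\{(u,e,\varepsilon):\varepsilon\neq0,\ s(u)=\varepsilon e\}
\end{equation*}
\cite[\S5.1]{Fu}. Let $C_0$ be the smooth locus of a reduced component of the cone. Normalize the closure, and take a general point over $C_0$. Near this point the normalization is smooth, and it has a coordinate $\eta$ such that $\{\eta=0\}$ is an open subset of $C_0$ and
\begin{equation}\label{cone}
\varepsilon=\eta^r,\qquad s(u)=\varepsilon e
\end{equation}
for some $r\geq1$. Where $\eta\neq0$, the pair $(u,\varepsilon)$ gives local coordinates.

\subsection{The boundary}

Put $d=h^0(R,(m+n)H)^G$ and $q=h^0(K_R)^{\chi}$. The Koszul complex gives
\begin{equation}\label{count}
\dim V_{m+n}=\dim V_m+\dim V_n-1+d,\qquad p_{m+n}=p_n+q+k.
\end{equation}
Let $g$ range over an affine subspace of $V_{m+n}$ which maps isomorphically to an affine chart of $\mathbb{P}H^0(R,(m+n)H)^G$. Let $B$ be the variety of all
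\begin{equation*}
\left((u,e),f_2,g,x_1,x_2,x_3,\ldots\right),\qquad (u,e)\in C_0,\quad \operatorname{div}(g|_R)=\sum Gx_i.
\end{equation*}
Here $S_2$ and $R$ are smooth, $R$ lies in the free locus, and the orbits $Gx_i$ are distinct, except that $x_1=x_2$ is allowed. Then $B$ is smooth, and by (\ref{count})
\begin{equation*}
\dim B=\dim U_{m+n}-1.
\end{equation*}

Choose $(u,e)$ and $f_2$ very general. Over them, take a component $B_0$ of $\{x_1=x_2\}$ which dominates $R^{2k+2}$ by means of $(x_3,\ldots,x_{2k+4})$. Our base point $b$ will be a very general point of $B_0$, and we replace $B$ by its component through $b$.

Adjoining the coordinate $\eta$ to a neighborhood of $b$ gives a manifold $\mathcal{B}$ in which $B$ is $\{\eta=0\}$. Over $\mathcal{B}$ consider the surfaces
\begin{equation*}
S'=\{f_1y=g,\ f_2+\varepsilon y=0\}
\end{equation*}
in the total space of $nH$, with $y$ the fiber coordinate. For $\varepsilon\neq0$, $S'$ projects isomorphically onto $\{F=0\}$. At $b$ it has one orbit of nodes, over $Gx_1$. These nodes persist along a smooth hypersurface $\mathcal{D}\subseteq\mathcal{B}$ transverse to $B$. Ordering $x_1,x_2$ amounts to taking the double cover branched along the nodal locus, and we construct $\mathcal{B}$ as this double cover for all small $\eta$. The family then has a simultaneous resolution, which we again call $S'$. Over $B$, it is obtained from $S_2$ by blowing up the orbits $Gx_i$ successively on the proper transform of $R$, and then removing that proper transform.

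The variations $f_2\dot f_1$, $f_1\dot f_2$, $\dot g$, together with $g$ and $f_1f_2$, span $V_{m+n}$. So, where $\eta\neq0$, $\mathcal{B}$ is locally isomorphic to $U_{m+n}$ or its double cover, and $\mathcal{D}$ corresponds to $D_{m+n}$.

\subsection{The limiting equations}

Over $B$, consider the classes in $H_2(S_1-R;\Q)^{\chi}$ which map to a multiple of $\lambda_1$, and the classes in $H_2(S';\Q)^{\chi}$ which vanish in $X_t$. Both kinds transport to $\HH_{m+n}$ when $\eta\neq0$. Each space contains $\TT=H_1(R;\Q)^{\chi}$, as tubes around $R$, and the two copies are identified up to sign by the transport. Let $\LL$ be the sum of the two spaces, glued along $\TT$. It is a variation of mixed Hodge structure on $B$, with
\begin{equation*}
0\rightarrow\TT\rightarrow\LL\rightarrow\Q\lambda_1\oplus\HH_n\oplus\EE\rightarrow0.
\end{equation*}
Here $\EE$ is the $\chi$-part of the space of divisors of degree zero supported on the orbits $Gx_i$, with $x_1$ and $x_2$ counted as different points. For $\lambda\in\LL$ we write $\theta\lambda_1$ and $\gamma$ for the first two components of its image.

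The preimage $\LL_0$ of $\EE$ is the $\chi$-part of the first homology of $R$ relative to these points. Indeed, the tube over a path closes up to a sphere in $S'$ when the ends of the path are zeros of $g$.

Choose a basis of $W_{m+n}/FW_0$ consisting of elements $f_1a_2$ with $a_2\in W_n$, lifts of a basis of $H^0(K_R)^{\chi}$, and elements $f_2a_1$ with $a_1\in W_m$. Since $F=f_1(f_2+\varepsilon y)$ when $f_1y=g$, adjunction shows that each $\operatorname{res}(a/F)$ extends to a regular form on $S'$ for $\varepsilon=0$. The periods on cycles from $S_1-R$ are integrals over fixed tubes. So all periods of $\lambda\in\LL_{\C}$ are holomorphic on $\mathcal{B}$. Let $\Psi_1\in\C^{p_n}$ and $\Psi_2\in\C^q$ be the first two groups of periods.

The third group is divisible by $\varepsilon$. On $S'$ we have $f_2=-\varepsilon y$, while near $S_1-R$ we have
\begin{equation*}
\frac{f_2a_1}{F}=\frac{a_1}{f_1}-\varepsilon\frac{a_1g}{f_1^2f_2}+\ldots,
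\end{equation*}
and the first term contributes $\theta s(u)=\theta\varepsilon e$ by (\ref{cone}). Let $\Psi_3\in\C^k$ be the third group divided by $\varepsilon$. We obtain a holomorphic map
\begin{equation*}
\Psi=(\Psi_1,\Psi_2,\Psi_3):\mathcal{B}\times\LL_{\C}\rightarrow\C^{p_{m+n}},
\end{equation*}
linear in $\lambda$. For $\eta\neq0$, it vanishes exactly when $\lambda$ is Hodge. Over $B$, up to non-zero constants:

i) $\Psi_1$ is the vector of periods of $\gamma$ on $S_2$;

ii) on $\LL_0$, $\Psi_2$ is the vector of integrals of the forms in $H^0(K_R)^{\chi}$;

iii) $\Psi_3-\theta e$ is the vector of periods of the residues of $a_1g/f_1^2f_2$.

\noindent In particular, over $B$ the components of $\Psi$ are algebraic sections of the dual of the de Rham bundle of $\LL$.

\begin{lemma}\label{complex}
At $b$, the map $(\Psi_2,\Psi_3):\TT_{\C}\rightarrow\C^{q+k}$ is surjective.
\end{lemma}

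\begin{proof}
The components of $\Psi_2$ span $H^0(K_R)^{\chi}$, so we must show that those of $\Psi_3$ are independent in $H^1(\cO_R)$. They come from forms on $S_2$ with a double pole along $R$ and leading coefficient $a_1g$. The class of such a form in $H^1(\cO_R)$ is the coboundary of $a_1g$ in the normal bundle sequence of $R\subseteq S_2$, twisted by $K_R$. So it suffices to show that $a_1=0$ in every solution of
\begin{equation}\label{theta}
df_1(\vartheta)=a_1g,\quad df_2(\vartheta)=0,\qquad \vartheta\in H^0(R,T_X\otimes K_R),\ a_1\in W_m/f_1W_0.
\end{equation}
For smooth $R$, the solutions with $a_1=0$ form the line $H^0(T_R\otimes K_R)$. The triples $(f_2,x_1,g)$, with $g|_R$ vanishing doubly at a smooth point $x_1$ of $R$, form an irreducible family. By semicontinuity it is enough to find one triple for which (\ref{theta}) has only a line of solutions.

Choose $k$ general points of $S_1$, so that no non-zero $a_1$ vanishes at all of them. Take $S_2$ general among the surfaces tangent to $S_1$ along their orbits. Then $R$ is irreducible, with nodes at these orbits and no other singularities. Take $g$ non-zero at the nodes. There $df_1$ and $df_2$ are proportional, so (\ref{theta}) forces $a_1=0$. Then $\vartheta$ is a section of $T_R\otimes K_R$, which is the structure sheaf of the normalization of $R$.
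\end{proof}

For $1\leq i\leq2k+1$, let $\Gamma_i\in\LL_0$ be the $\chi$-part of a path from $x_3$ to $x_{3+i}$. Since $b$ is very general in $B_0$,
\begin{equation}\label{tors}
\text{no non-zero combination of the }\partial\Gamma_i\text{ is torsion in }\operatorname{Jac}(R).
\end{equation}

\begin{lemma}\label{real}
For $b$ in a dense open subset of $B_0$, the map $(\Psi_2,\Psi_3)$ is an $\R$-linear isomorphism from $\TT_{\R}\oplus\langle\Gamma_1,\ldots,\Gamma_{2k}\rangle_{\R}$ onto $\C^{q+k}$.
\end{lemma}

\begin{proof}
Both sides have real dimension $2q+2k$. Call the map $\psi_b$; we need $\det(\psi_b,\overline{\psi_b})\neq0$. If this determinant vanished on an open set, then $\det(\psi_b,\overline{\psi_{b'}})$ would vanish for all $b,b'$ in the universal cover of $B_0$, since it is holomorphic in $b$ and antiholomorphic in $b'$.

Loops in $B_0$ fix $\TT$ and replace $\Gamma_i$ by $\Gamma_i+\tau_i$. Because $B_0$ dominates $R^{2k+2}$, the tuple $(\tau_i)$ runs through a lattice of full rank in $\TT^{2k}$. Taking for $b'$ the translates of $b$, we find that a certain determinant vanishes for all $\tau_i\in\TT_{\C}$. Its columns are the vectors $(\psi\tau,\bar\psi\tau)$, for $\tau$ in a basis of $\TT$, and the vectors
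\begin{equation*}
(\psi\Gamma_i,\ \bar\psi\Gamma_i+\bar\psi\tau_i).
\end{equation*}
The first vectors are independent, by the Hodge decomposition on $R$. By Lemma \ref{complex} their span surjects onto the first factor $\C^{q+k}$, and the vectors $\bar\psi\tau_i$ can be chosen arbitrarily. So the term of degree $2k$ in the $\tau_i$ is non-zero, a contradiction.
\end{proof}

We take $b$ as in Lemma \ref{real}. Since $\Psi_1$ vanishes on $\LL_0$ and maps $\HH_{n,\R}$ onto $\C^{p_n}$,
\begin{equation}\label{onto}
\Psi(b,\cdot):\LL_{\R}\rightarrow\C^{p_{m+n}}\quad\text{is surjective.}
\end{equation}
Let $\mathcal{S}$ be its kernel. On $\mathcal{S}$, the number $\theta$ is arbitrary and $\gamma$ is an arbitrary real Hodge class. Choose $\lambda_0\in\mathcal{S}$ with $\gamma\neq0$, and so general that
\begin{equation}\label{gen}
\text{every subspace defined over }\Q\text{ which contains }\lambda_0\text{ contains }\mathcal{S}.
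\end{equation}

\subsection{The dimension estimate}

\begin{proposition}\label{estimate}
The set $\{y\in B:\Psi(y,\lambda_0)=0\}$ has dimension at most $v-1$ at $b$.
\end{proposition}

\begin{proof}
Since $v\geq1$, we need only consider an irreducible component $\Lambda$ of the germ which has positive dimension. Let $Y$ be its Zariski closure and $\M_Y$ the group attached to $\LL$. The point $b$ is Hodge-generic for $\HH_n$ and for $\TT$. So the image of $\M_Y$ in each of $SO(\HH_n)$ and $Sp(\TT)$ is trivial or everything. Also, either $t$ is constant on $B$ or its value at $b$ is general, so Lemma \ref{torelli} applies near $b$. Let $\K$ be the identity component of the kernel of $\M_Y\rightarrow SO(\HH_n)$. It acts trivially on $\LL/\TT$. We claim that
\begin{equation}\label{claim}
\K\lambda_0\text{ is dense in }\lambda_0+\TT_{\C}.
\end{equation}

\emph{Case 1: $\M_Y$ surjects onto $Sp(\TT)$.} Then so does $\K$, since the two simple groups are not isogenous. In the action of $\K$ on the affine space $\lambda_0+\TT_{\C}$, the group of translations is $0$ or $\TT_{\C}$. In the first case there is a fixed point, and its complement is one orbit. So (\ref{claim}) holds unless $\K$ fixes $\lambda_0$.

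Suppose it does. The space $\LL^{\K}$ is defined over $\Q$, so it contains $\mathcal{S}$ by (\ref{gen}). By Lemma \ref{real}, $\mathcal{S}$ meets $\TT_{\R}\oplus\langle\Gamma_1,\ldots,\Gamma_{2k+1}\rangle_{\R}$ non-trivially. Hence $\LL^{\K}$ contains a non-zero rational element $\Gamma$ of this space. Since $\LL^{\K}\cap\TT=0$, we have $\partial\Gamma\neq0$. Since $\M_Y$ preserves $\LL^{\K}$ and acts trivially on $\EE$, it fixes $\Gamma$.

By the theorem of the fixed part \cite{SZ}, the invariants of $\M_Y$ in $\LL_0$ form a mixed Hodge substructure. It meets $\TT$ trivially, so it is of type $(0,0)$. By Abel's theorem $\partial\Gamma$ is then torsion along $Y$, contrary to (\ref{tors}).

\emph{Case 2: $\M_Y$ acts trivially on $\TT$.} By Lemma \ref{torelli}, $t$ and $R$ are constant on $Y$. So $S_1$ is constant, and $f_2$ moves, up to scalars, in a translate of $f_1V_{n-m}$. The traces on $H^0(nH)$ of the elements $h\neq1$ of $G$ are $O(n)$, so
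\begin{equation*}
p_n=\dim V_n+O(n)>\dim V_{n-m}.
\end{equation*}
Since $\gamma\neq0$ stays Hodge along $\Lambda$, Corollary \ref{dim}, applied to the image of $\Lambda$ in $U_n$, shows that $S_2$ is constant. Then $g$ is not constant, since otherwise $\Psi_3=0$ would determine $e$ and $\Lambda$ would be a point. (Here $\theta\neq0$ by (\ref{gen}).)

Let $J$ be an abelian variety with rational homology $\TT$. Since $b$ is Hodge-generic, $J$ is simple and its endomorphism algebra is $\Q$. The points $x_i$ define, up to isogeny, a map $Y\rightarrow\Hom(\EE,J)$, and the monodromy of $\LL$ is the induced map on $H_1$. The differences of points of the image generate $\Hom(\EE/A,J)$ for some subspace $A\subseteq\EE$. Thus
\begin{equation*}
\K=\M_Y=\Hom(\EE/A,\TT).
\end{equation*}
So (\ref{claim}) holds unless the $\EE$-component of $\lambda_0$ lies in $A_{\R}$. In that event the same is true for all of $\mathcal{S}$, by (\ref{gen}), and Lemma \ref{real} gives $\dim\EE/A\leq2k$.

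Take a tangent vector at a general point of $Y$ with $\dot g\neq0$. The linear forms $\omega\mapsto\omega(\dot x_i)$ on $H^0(K_R)^{\chi}$ then span a space of dimension at most $2k+1$. Any $2k+2$ orbits impose independent conditions on $H^0(K_R)^{\chi}$, so at most $2k+1$ orbits move. Hence $\dot g/g$ is a non-constant function on $R$ with simple poles at no more than $(2k+1)|G|$ points. These points impose independent conditions on $H^0(K_R)$, since $n\gg m$, and this contradicts the residue theorem. So (\ref{claim}) is proved.

We now apply Corollary \ref{AS}. The conclusion of Lemma \ref{complex} holds at a general point of $Y$, since it holds at $b$. If $(t,S_2)$ varies on $Y$, then $\M_Y$ surjects onto $SO(\HH_n)$. On the orbit of $\lambda_0$, the equation $\Psi_1=0$ imposes $p_n$ conditions. By (\ref{claim}), the other equations impose $q+k$ more. So
\begin{equation*}
\dim\Lambda\leq\dim B-p_{m+n}=v-1.
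\end{equation*}
If $(t,S_2)$ is constant on $Y$, then $\dim Y\leq\dim B-(\dim V_n-1)$, and (\ref{claim}) gives
\begin{equation*}
\dim\Lambda\leq\dim Y-q-k\leq v-1-(v_n-\dim T)\leq v-1.\qedhere
\end{equation*}
\end{proof}

\section{The main theorem}\label{mainsec}

\begin{theorem}\label{main}
In the situation of \ref{set}, assume (\ref{hyp}). Then $\sum_{h\in G}\chi(h)hZ$ vanishes in $\mathcal{A}$ for every homologically trivial one-cycle $Z$ on a fiber of $X/T$.
\end{theorem}

\begin{proof}
By Lemma \ref{rep} the class in question comes from a Hodge class $\lambda_1$ in some large degree $m$. Call it $c_1$, and make the constructions of \S\ref{red}. By (\ref{onto}),
\begin{equation*}
\mathcal{Z}=\{\Psi=0\}\subseteq\mathcal{B}\times\LL_{\C}
\end{equation*}
is a manifold of dimension $v+\dim\LL$ near $(b,\lambda_0)$. By Proposition \ref{estimate} there are functions $\eta_2,\ldots,\eta_v$ on $\mathcal{B}$ such that $(\eta,\eta_2,\ldots,\eta_v,\lambda)$ is finite at $(b,\lambda_0)$. After shrinking, this is a finite map of $\mathcal{Z}$ onto $\Delta^v\times O$, where $O$ is a neighborhood of $\lambda_0$. For $\lambda\in O$, each irreducible component of the fiber $\mathcal{Z}_{\lambda}$ has dimension at least $v$, so it surjects onto $\Delta^v$. Thus
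\begin{equation}\label{reach}
\text{every component of }\mathcal{Z}_{\lambda}\text{ meets }B\text{ and is not contained in }B.
\end{equation}

We next find classes to which Proposition \ref{key} applies. Choose a good and very general point $z\in\mathcal{D}-B$ close to $b$. By (\ref{onto}) there is a real class $\lambda$ close to $\lambda_0$ which is Hodge at $z$. Its image in $\HH_{m+n}$ is not a multiple of $\delta$, because $\gamma\neq0$ and so $\lambda$ meets some cycle from $S_2-R$ non-trivially. By Corollary \ref{dim}, its locus in $\mathcal{D}$ has the expected dimension $v-1$ at $z$. So the map of manifolds
\begin{equation*}
\mathcal{Z}\cap(\mathcal{D}\times\LL_{\C})\rightarrow\LL_{\C}
\end{equation*}
is open near $(z,\lambda)$. Its critical values lie in a countable union of complex submanifolds of positive codimension, and these meet $\LL_{\R}$ in a set of measure zero. Also, intersection with $\delta$ is a non-zero linear form on $\LL$, since $\delta$ comes from $\LL_0$. Hence there is a non-empty open set $O'\subseteq O\cap\LL_{\R}$ such that every rational $\lambda\in O'$ satisfies the hypotheses of Proposition \ref{key} at some point of $\mathcal{Z}_{\lambda}$. Then $c$ vanishes on the component of $\mathcal{Z}_{\lambda}$ through that point, away from $B\cup\mathcal{D}$.

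By (\ref{reach}) this component contains a disk whose center is in $B$ and whose other points are outside $B\cup\mathcal{D}$. Let $Z_0$ be the divisor on $S_1\cup S_2$ given by Lemma \ref{limit}. A cycle $\alpha$ in $S_1-R$ has $Z_0\cdot\alpha=\theta\lambda_1\cdot\alpha$, and a cycle $\alpha$ in $S_2-R$ has $Z_0\cdot\alpha=\gamma\cdot\alpha$. Such cycles span the orthogonal complement of $[R]$ in $H_2(S_i;\Q)$. So in $\mathcal{A}$ we have
\begin{equation*}
0=Z_0=\theta c_1+c(w,\gamma)+a[R]
\end{equation*}
for some $a\in\Q$, where $w\in U_n^{\circ}$ corresponds to $S_2$. Here we have used that $C_0$ lies over a connected locus for $\lambda_1$. Taking degrees gives $a=0$.

Finally, let $\lambda$ run through infinitely many rational points of $O'$ with the same $\gamma$ and different $\theta$. The points $w$ stay in a relatively compact neighborhood, which meets only finitely many components of the locus of $\gamma$. So $c(w,\gamma)$ is the same for two different values of $\theta$. Subtracting, we get $c_1=0$.
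\end{proof}

\subsection{Integral coefficients}

To remove denominators we need the generalized Hodge conjecture for $H^3(X)^{\chi}$. Let $J_{\mathrm{alg}}\subseteq J(X)$ be the Abel--Jacobi image of the algebraically trivial cycles.

\begin{lemma}\label{ghc}
If $T$ is a point and (\ref{hyp}) holds, then $H_3(X;\Q)^{\chi}\subseteq H_1(J_{\mathrm{alg}};\Q)$.
\end{lemma}

\begin{proof}
Let $Q$ be the quotient of $H_3(X;\Q)^{\chi}$ by $H_1(J_{\mathrm{alg}};\Q)^{\chi}$, and suppose $Q\neq0$. The groups $H_3(X,S)$ give a variation
\begin{equation*}
0\rightarrow Q\rightarrow\VV\rightarrow\HH_n\rightarrow0
\end{equation*}
on $U_n^{\circ}$. Suppose its push-out along some $\alpha\in Q^{\vee}\subseteq H^3(X;\Q)$ splits as a local system. By the Leray spectral sequence of a general pencil, and weights, $\alpha$ vanishes on the union of the smooth members, away from the base locus. So $\alpha$ is supported on a divisor, and its Poincar\'e dual lies in $H_1(J_{\mathrm{alg}};\Q)$. The intersection form is non-degenerate on this sub-Hodge structure, so $\alpha=0$.

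It follows that the connected monodromy group of $\VV$ is $\Hom(\HH_n,Q)\rtimes SO(\HH_n)$. The same is true on any positive-dimensional subvariety through a very general point $u$, since a normal subgroup which surjects onto $SO(\HH_n)$ is the whole group.

Lift a real Hodge class $\lambda\neq0$ at $u$ to $\tilde\lambda\in F^0\VV_u$. By Corollary \ref{AS}, the locus where $\tilde\lambda$ stays in $F^0$ has dimension at most $\max(0,v_n-\frac12\dim Q)<v_n$. By semicontinuity the same holds for nearby points and classes. On the other hand the locus of $\lambda$ has dimension $v_n$, by Corollary \ref{dim}, so nearby rational classes have loci of dimension $v_n$ passing near $u$. Along such a locus the Abel--Jacobi invariant is constant modulo $J_{\mathrm{alg}}$. This says that a lift which lies in $F^0$ at one point stays in $F^0$, a contradiction.
\end{proof}

\begin{lemma}\label{ms}
On a smooth projective threefold, let $Z$ be a homologically trivial one-cycle which is torsion in the Griffiths group and whose Abel--Jacobi invariant lies in $J_{\mathrm{alg}}$. Then $Z$ is algebraically trivial.
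\end{lemma}

\begin{proof}
The algebraically trivial classes form a divisible subgroup of $CH^2$, so we may assume $Z$ is torsion in $CH^2$. Some abelian variety of algebraically trivial classes surjects onto $J_{\mathrm{alg}}$, and its torsion surjects onto the torsion. So we may also assume that the invariant of $Z$ is zero. By the theorem of Merkurjev and Suslin, the Abel--Jacobi map is injective on torsion classes of codimension two \cite{Mu}.
\end{proof}

\subsection{The three applications}

\begin{proof}[Proof of Theorem \ref{C}]
Take $G$ trivial. Then $p_n=\dim V_n-1$, so $v_n=\dim T=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
At a fixed point, an involution preserving the three-form has eigenvalues $1,-1,-1$, so it fixes a curve. It is therefore enough to prove the second statement.

Let $\tau=\sigma^{2^j}\neq1$, and take $G=\langle\tau\rangle$ and $\chi(\tau)=-1$. Then $W_0=0$, and
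\begin{equation*}
v_n=-1+\frac{2}{|G|}\sum_{\chi(h)=-1}\operatorname{tr}\left(h\,|\,H^0(nH)\right).
\end{equation*}
Along a curve $C$ fixed by $h$, the normal eigenvalues are $\zeta_C^{\pm1}$. By the holomorphic Lefschetz formula the trace of $h$ is
\begin{equation*}
n\sum\nolimits_C\frac{H\cdot C}{|1-\zeta_C|^2}+O(1).
\end{equation*}
So $v_n\rightarrow\infty$. By Theorem \ref{main}, no $\sigma^{2^j}$ has the eigenvalue $-1$ on $\Griff(X)_{\Q}$, and so $\sigma$ acts trivially on that space. In the same way Lemma \ref{ghc} gives $(\sigma-1)J(X)\subseteq J_{\mathrm{alg}}$. Apply Lemma \ref{ms} to $\sigma Z-Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We may assume the action is faithful. If a non-trivial element fixes a divisor, then $K_{X/G}$ has negative degree on general complete-intersection curves. So $X'$ is uniruled \cite{MM}, its zero-cycles are supported on a surface, and $\Griff(X')=0$ by \cite{BS}.

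Otherwise take $\chi$ trivial, and let $P(n)$ be the Euler characteristic of $H^*(X,nH)^G$. In the Lefschetz formula for $P$, the identity contributes an odd polynomial and the other elements contribute polynomials of degree $\leq1$. So $P(n)+P(-n)=2P(0)=2$. By Serre duality $p_n=-P(-n)$, and therefore $v_n=1$.

Resolve $X\dashrightarrow X'$ by equivariant blow-ups. These do not change the Griffiths group, and they add to $J(X)$ only Jacobians of curves. So Theorem \ref{main} shows that $\Griff(X')$ is torsion, and Lemma \ref{ghc} that $J(X')=J_{\mathrm{alg}}$. Apply Lemma \ref{ms}.
\end{proof}

The hypothesis (\ref{hyp}) cannot be weakened to $v_n\geq0$. For a single threefold with no group we have $v_n=0$, and the conclusion of Theorem \ref{main} fails for the very general quintic. The method does not reach free involutions, for which $v_n=-1$, or automorphisms of odd order which preserve the three-form. Nor does it give the statements about zero-cycles that the generalized Bloch conjecture predicts, or the variational form of the generalized Hodge conjecture considered in \cite{C2}.

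\section{An example}

Let $X_0$ be a very general quintic threefold, and let $C$ and $C'$ be any two curves on it, of degrees $d$ and $d'$. The cycles
\begin{equation*}
d'C-dC'
\end{equation*}
are homologically trivial. By \cite{C1}, those coming from rigid rational curves already span an infinite-dimensional subspace of $\Griff(X_0)_{\Q}$. Now move $X_0$ in a general pencil, and delete from the base the singular members and any other finite set not containing $X_0$. Theorem \ref{C} says that this one parameter is enough to destroy all of these invariants:

\begin{corollary}
For this family, the classes in $\mathcal{A}$ of all curves on $X_0$ span a space of dimension one, and the class of a curve depends only on its degree.
\end{corollary}

\end{document}
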